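\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\DW}{\mathrm{DW}}
\newcommand{\As}{\mathrm{As}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

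\begin{document}

\begin{center}
{\bf\Large On third homologies of finite groups and the simplicial volume}

\vskip 0.5pc
{\bf\Large via the Dijkgraaf-Witten invariant}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 1pc
\begin{abstract}
\noindent
We prove a formula which recovers the simplicial volume of every closed oriented 3-manifold from its Dijkgraaf-Witten invariants. The volume is the growth rate of the $\ell^1$-norms of multiples of the fundamental class in the third homologies of finite groups. For a hyperbolic manifold, the groups $\SL_2(\F_p)$ suffice. We further show that, if the target has positive simplicial volume, the degree of any homomorphism between profinite completions of 3-manifold groups is an ordinary integer and obeys Gromov's inequality. If the target has zero simplicial volume, all profinite integers occur as degrees from a single manifold. As an application, we express the simplicial volume of every knot complement as a limit of invariants of finite quandles.
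\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented 3-manifold and $G$ a finite group. A homomorphism $\varphi:\pi_1(M)\to G$ carries the fundamental class of $M$ into the finite abelian group $H_3(G)$. The Dijkgraaf-Witten invariant \cite{DW}, in its universal form, is the list of the resulting classes:
\begin{equation}\label{DW}
\DW_G(M):=\sum_{\varphi\in\Hom(\pi_1(M),G)}\{\varphi_*[M]\}\ \in\ \Z[H_3(G)].
\end{equation}
Nosaka \cite{No1} related parts of this sum, for cyclic branched covers of $S^3$, to quandle cocycle invariants (see also \cite{Kab}). His tool was a lift of the chain map of Inoue and Kabaya \cite{IK}; he has since described quandle homology and this map by means of loop spaces \cite{No2,No3}. The chain map was originally designed to compute hyperbolic volume, with $\PSL_2(\C)$ in the role of $G$. It is therefore natural to ask what remains of the volume when $G$ is finite. The real-valued volume cocycle has no direct analogue, because $H^3(G;\R)=0$.

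There are several studies of volume by finite methods. The simplicial volume of a closed aspherical 3-manifold is a limit of normalized integral simplicial volumes of its finite covers \cite{FLPS,FLMQ}; these are, however, computed in infinite groups. Liu \cite{Liu} used $K_3$ of number fields to show that the profinite completion determines the hyperbolic volume, assuming a conjecture on $p$-adic regulators. Xu's recent genuineness theorem realizes profinite isomorphisms between hyperbolic 3-manifold groups by actual isomorphisms; see \cite{BS}, where it is applied to the classification of knots, and see \cite{Dar} for the relation to quandle colorings. These last results compare two manifolds with the same finite quotients. They give no formula for the volume, and they do not apply to homomorphisms other than isomorphisms.

This paper gives such a formula. For $\alpha\in H_3(G)$, let $\|\alpha\|_\Z$ be the least number of simplices in a cycle representing $\alpha$. We show (Theorem \ref{thmA}) that the simplicial volume of every closed oriented 3-manifold is
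\begin{equation}\label{main}
\|M\|=\lim_{k\to\infty}\ \frac1k\ \sup_{G\ \text{finite}}\ \max_{\varphi:\pi_1(M)\to G}\ \|k\cdot\varphi_*[M]\|_\Z .
\end{equation}
The right side depends on $M$ only through the invariants \eqref{DW}. If $M$ is hyperbolic, it is enough to let $G$ run over the groups $\SL_2(\F_p)$ with $p$ prime (Theorem \ref{thmB}). The formula is not a formal consequence of residual finiteness: for a hyperbolic surface, the analogous limit is zero (Remark \ref{surface}).

Next, we study continuous homomorphisms $\widehat{\pi_1(N)}\to\widehat{\pi_1(M)}$. When $M$ is aspherical, each of them has a degree, which a priori is an element of $\Zh$. We obtain a dichotomy (Theorem \ref{thmC}). If $\|M\|>0$, the degree is always an integer $d$, and $|d|\cdot\|M\|\le\|N\|$. If $\|M\|=0$, there is a single $N$ for which every element of $\Zh$ is a degree. Thus Gromov's bound on mapping degrees can be seen in finite quotients, whereas the bound given by the Seifert volume \cite{BG} cannot. We also obtain a profinite version of Soma's finiteness theorem (Corollary \ref{corC}).

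Finally, we return to quandles. The simplicial volume of every knot complement is a limit of norms of the classes which \cite{No1} attaches to colorings by finite quandles (Theorem \ref{thmD}). This is an analogue, for these invariants, of the volume conjecture \cite{MM}; we make no claim about the colored Jones polynomial.

The main point is the lower bound in \eqref{main}. Cycles with at most $n$ simplices have finitely many combinatorial types. Hence their realizations in $\SL_2$ are the points of a scheme of finite type over $\Z$, and an \'etale Chern class is constant on each component of this scheme. If a class over a number field has a short representative modulo almost every prime, then Chebotarev's theorem provides a short cycle in characteristic zero with the same class in $K_3$ modulo torsion, and so with the same volume. The detection of $K_3$ by reduction modulo primes is a known idea \cite{AB,CGZ}, and the use of $K_3$ in questions on finite quotients is due to \cite{Liu}. For non-hyperbolic manifolds we also need a quantitative form of the virtual positivity of representation volumes, proved by Derbez, Liu and Wang \cite{DLW}; we include a direct proof of it.

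The results are stated in \S\ref{S2}. In \S\ref{S3} we prove the volume formulas and the first half of the dichotomy, using a key lemma on reductions modulo primes. In \S\ref{S4} we construct the required representations. In \S\ref{S5} we treat graph manifolds and knots.

\vskip 0.5pc
\noindent{\bf Notation and convention.}
The letters $M$ and $N$ denote closed connected oriented 3-manifolds. Homology has integral coefficients. We write $\Zh=\prod_\ell\Z_\ell$, and $v_3$ is the volume of the regular ideal tetrahedron in $\HH^3$. Number fields are subfields of $\Qb\subset\C$. ``Almost all'' means ``all but finitely many''.

\section{Results}\label{S2}

\subsection{Review of $\ell^1$-norms and the Dijkgraaf-Witten invariant}

The bar complex of a group $G$ has the basis $[g_1|\cdots|g_n]$ in degree $n$, and
\begin{equation}\label{bar}
\partial[a|b|c]=[b|c]-[ab|c]+[a|bc]-[a|b].
\end{equation}
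The norm of a chain is the sum of the absolute values of its coefficients. For $\alpha\in H_3(G)$, let $\|\alpha\|_\Z$ be the least norm of an integral cycle representing $\alpha$. Group homomorphisms do not increase this number. We use the same notation for the singular homology of a space.

The {\it simplicial volume} $\|M\|$ is the infimum of the norms of real singular cycles representing $[M]$. By geometrization and \cite{Gro,Thu,So1}, the number $v_3\|M\|$ is the total volume of the hyperbolic pieces of $M$.

Every homomorphism $H_3(G)\to U(1)$ is given by a 3-cocycle. So, by Fourier inversion, the sum \eqref{DW} carries the same information as the numerical Dijkgraaf-Witten invariants for all classes in $H^3(G;U(1))$.

\begin{defn}
For an integer $k\ge1$ and a finite group $G$, let $L_k(M;G)$ be the maximum of $\|k\alpha\|_\Z$ over the classes $\alpha$ which appear in $\DW_G(M)$. Put
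\[
L_k(M):=\sup_{G}L_k(M;G),\qquad
L_k^{\SL}(M):=\limsup_{p\to\infty}L_k\bigl(M;\SL_2(\F_p)\bigr),
\]
where $G$ runs over all finite groups and $p$ over the primes.
\end{defn}

\subsection{Results on the simplicial volume}

\begin{thm}\label{thmA}
For every closed oriented 3-manifold $M$ and every $k\ge1$,
\[
k\,\|M\|\ \le\ L_k(M)\ \le\ \|k[M]\|_\Z .
\]
Consequently $\lim_{k\to\infty}L_k(M)/k=\|M\|$.
\end{thm}

\begin{thm}\label{thmB}
If $M$ is hyperbolic, then
\[
\vol(M)=v_3\cdot\lim_{k\to\infty}\frac{L_k^{\SL}(M)}{k}.
\]
\end{thm}

\subsection{Degrees of profinite homomorphisms}

Since $H_3(G)$ is finite for a finite group $G$, it is a $\Zh$-module.

\begin{defn}
Let $\widehat D(N,M)$ be the set of $\mu\in\Zh$ with the following property: whenever $G$ is finite and a class $\alpha$ appears in $\DW_G(M)$, the class $\mu\alpha$ appears in $\DW_G(N)$.
\end{defn}

Clearly $\widehat D(N,M)$ contains the degree of every map $N\to M$. An inverse limit of non-empty finite sets is non-empty. Therefore $\mu\in\widehat D(N,M)$ if and only if there is a continuous homomorphism $f:\widehat{\pi_1(N)}\to\widehat{\pi_1(M)}$ with
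\begin{equation}\label{degree}
f_*[N]=\mu\,[M]\ \in\ \varprojlim H_3(G),
\end{equation}
where $G$ runs over the finite quotients of $\pi_1(M)$. The group $\pi_1(M)$ is good in the sense of Serre (see \cite{AFW}). Hence, if $M$ is aspherical, the limit in \eqref{degree} is the free $\Zh$-module on $[M]$. In this case every $f$ has a well-defined {\it degree} $\mu\in\Zh$.

\begin{thm}\label{thmC}
Let $M$ be a closed oriented 3-manifold.
\begin{enumerate}
\item[\rm(i)] If $\|M\|>0$, then for every $N$,
\[
\widehat D(N,M)\ \subset\ \{\,d\in\Z\ :\ |d|\cdot\|M\|\le\|N\|\,\}.
\]
\item[\rm(ii)] If $\|M\|=0$, then $\widehat D(N,M)=\Zh$ for some $N$. In particular, the sequence $L_k(M)$ is bounded.
\end{enumerate}
\end{thm}

For an isomorphism between the completions of two hyperbolic manifold groups, the conclusion of (i) also follows from Xu's theorem. We do not use that theorem.

\begin{cor}\label{corC}
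\begin{enumerate}
\item[\rm(a)] For each $N$, there are only finitely many closed hyperbolic 3-manifolds $M$ with $\widehat D(N,M)\ne\{0\}$.
\item[\rm(b)] If $M$ is aspherical and $\|M\|>0$, then every continuous endomorphism of $\widehat{\pi_1(M)}$ either has degree $0$ or is an automorphism of degree $\pm1$.
\end{enumerate}
\end{cor}

For degrees of actual maps, (a) is a theorem of Soma \cite{So2}.

\subsection{Quandle colorings and cyclic branched covers}\label{S24}

We recall a construction used in \cite[\S3]{No1}. Let $(X,\lhd)$ be a finite connected quandle, with associated group
\[
\As(X)=\langle\, e_x\ (x\in X)\mid e_{x\lhd y}=e_y^{-1}e_xe_y\,\rangle .
\]
The kernel of the homomorphism $\epsilon_X:\As(X)\to\Z$, $e_x\mapsto1$, is the commutator subgroup. It is finite, since the center of $\As(X)$ has finite index.

Suppose that the type of $X$ divides $t$; that is, the $t$-th power of every map $x\mapsto x\lhd y$ is the identity. Then $e_x^t$ is central and independent of $x$. An $X$-coloring $\CC$ of a knot $K$ gives a homomorphism $\pi_1(S^3\setminus K)\to\As(X)/\langle e_x^t\rangle$, which kills the $t$-th power of a meridian. On the kernels of the maps to $\Z/t$, it induces
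\[
\Gamma_\CC:\pi_1(\widehat C^{\,t}_K)\longrightarrow\Ker(\epsilon_X),
\]
where $\widehat C^{\,t}_K$ is the $t$-fold cyclic cover of $S^3$ branched over $K$. Put
\[
\Theta_{X,t}(\CC):=(\Gamma_\CC)_*[\widehat C^{\,t}_K]\ \in\ H_3(\Ker(\epsilon_X)).
\]
When $X$ has type exactly $t$, these classes make up the $\Z$-equivariant part of the Dijkgraaf-Witten invariant studied in \cite{No1}.

\begin{thm}\label{thmD}
For every knot $K\subset S^3$, the simplicial volume of the complement is
\[
\|S^3\setminus K\|=\lim_{t\to\infty}\ \lim_{k\to\infty}\ \frac1{kt}\ \sup_{X}\ \max_{\CC}\ \|k\cdot\Theta_{X,t}(\CC)\|_\Z .
\]
Here $X$ runs over the finite connected quandles whose type divides $t$, and $\CC$ runs over the $X$-colorings of $K$.
\end{thm}

\section{Proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}(i)}\label{S3}

After some preliminaries in \S\ref{S31}, we state a key lemma and deduce the theorems in \S\ref{S32}. The key lemma is proved in \S\ref{S33}.

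\subsection{Review of the volume class, and two lemmas on norms}\label{S31}

Fix $o\in\HH^3$. Assign to $[a|b|c]$ the signed volume of the geodesic tetrahedron with vertices $o,\ ao,\ abo,\ abco$. This defines a homomorphism $\vol:H_3(\SL_2(\C))\to\R$, and likewise for $\PSL_2(\C)$. For a representation $\rho$ of $\pi_1(M)$, we write $\vol(\rho):=\vol(\rho_*[M])$. We use the following standard facts.

\begin{enumerate}
\item[(V1)] $|\vol(\alpha)|\le v_3\|\alpha\|_\Z$ for every $\alpha$.
\item[(V2)] The map $\vol$ factors through $H_3(\SL(\C))$, where $\SL=\bigcup_n\SL_n$. Indeed, it is the restriction of a multiple of the Borel class; see \cite{Dup}.
\item[(V3)] The number $\vol(\rho)$ is the integral over $M$ of the pull-back of the volume form by any piecewise smooth section of the associated flat $\HH^3$-bundle. It is constant on each connected component of $\Hom(\pi_1(M),\SL_2(\C))$; see \cite{BCG}.
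\end{enumerate}

There are finitely many such components, and each contains a $\Qb$-point. So $\vol(\rho)$ takes finitely many values, and each value is attained by a representation over a ring of $S$-integers of a number field.

\begin{lem}\label{lem1}
\begin{enumerate}
\item[\rm(a)] $L_k(M)\le\|k[M]\|_\Z$, and $\lim_{k\to\infty}\|k[M]\|_\Z/k=\|M\|$.
\item[\rm(b)] Let $M'\to M$ be a connected $D$-fold cover, and let $\varphi':\pi_1(M')\to G'$ be a homomorphism to a finite group. Then there are a finite quotient $\varphi:\pi_1(M)\to G$ and a homomorphism $\tau:H_3(G)\to H_3(G')$ such that
\[
\tau(\varphi_*[M])=\varphi'_*[M'],\qquad \|\tau(\alpha)\|_\Z\le D\,\|\alpha\|_\Z\quad\text{for all }\alpha .
\]
In particular, $L_k(M')\le D\cdot L_k(M)$. Moreover, for every $\psi:\pi_1(N)\to G$, the class $\tau(\psi_*[N])$ is represented by a map $N'\to BG'$, where $N'$ is a possibly disconnected $D$-fold cover of $N$.
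\end{enumerate}
\end{lem}

\begin{proof}
(a) In a path-connected space, join every point to the base point by a path. The consecutive edges of a singular simplex then give a basis element of the bar complex of the fundamental group. This chain map induces the classifying map on homology and does not increase norms. The inequality follows.

The limit exists by subadditivity and equals the infimum, which is at least $\|M\|$. Conversely, a real fundamental cycle can be approximated by rational ones with the same support, and we may clear their denominators.

(b) Take a normal subgroup $\Lambda$ of finite index in $\pi_1(M)$ which lies in $\Ker\varphi'$. Put $G=\pi_1(M)/\Lambda$ and $H=\pi_1(M')/\Lambda$. Let $\tau$ be the transfer of the $D$-fold cover $BH\to BG$, followed by the map induced by $H\to G'$. The transfer replaces a simplex by its $D$ lifts, so the argument of (a) gives the norm estimate. The other assertions follow from the naturality of the transfer under pull-backs of covers.
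\end{proof}

By a {\it marked group} we mean a pair $(\Gamma,z)$ of a finitely generated group $\Gamma$ and a class $z\in H_3(\Gamma)$.

\begin{lem}\label{lem2}
For each $n$ there is a finite set $\ZZ_n$ of marked groups $(\Gamma,z)$, all with $\|z\|_\Z\le n$, having the following property. If $G$ is any group and $\alpha\in H_3(G)$ satisfies $\|\alpha\|_\Z\le n$, then $\alpha=\sigma_*z$ for some $(\Gamma,z)\in\ZZ_n$ and some $\sigma:\Gamma\to G$.
\end{lem}

\begin{proof}
Represent $\alpha$ by a cycle $\sum_{i=1}^{r}\varepsilon_i[a_i|b_i|c_i]$ with $r\le n$ and $\varepsilon_i=\pm1$. The $4r$ signed faces given by \eqref{bar} cancel in pairs; choose such a pairing. Let $\Gamma$ be generated by $3r$ symbols $a_i,b_i,c_i$, subject to the relations which identify the two entries of each pair of faces. The same formula defines a cycle $z$ of $\Gamma$, and it maps to the given cycle. The pair $(\Gamma,z)$ depends only on $r$, the signs and the pairing.
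\end{proof}

\subsection{A key lemma and proofs of the theorems}\label{S32}

Let $\OO$ be the ring of $S$-integers of a number field, where $S$ is a finite set of primes. A prime $v$ of $\OO$ has {\it degree one} if $\OO/v$ is a prime field. For $\alpha\in H_3(\SL_2(\OO))$, we denote its image in $H_3(\SL_2(\OO/v))$ by $\alpha_v$.

\begin{lem}[Key lemma]\label{key}
Let $\alpha\in H_3(\SL_2(\OO))$ satisfy $\vol(\alpha)\ne0$. Let $\mu\in\Zh$, and let $\ZZ$ be a finite set of marked groups. Suppose that, for almost all primes $v$ of degree one, there are $(\Gamma,z)\in\ZZ$ and $\sigma:\Gamma\to\SL_2(\OO/v)$ with
\[
\sigma_*z=\mu\,\alpha_v .
\]
Then $\mu$ is an integer, and there are $(\Gamma,z)\in\ZZ$ and $\rho:\Gamma\to\SL_2(\C)$ with
\[
\vol(\rho_*z)=\mu\cdot\vol(\alpha).
\]
\end{lem}

No compatibility is assumed among the homomorphisms $\sigma$ for different primes. To treat non-hyperbolic manifolds, we also need the following, which is proved in \S\ref{S4}.

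\begin{prop}[cf.\ \cite{DLW}]\label{virtual}
For every $M$ and every $\varepsilon>0$, there are a connected finite cover $M'\to M$, say of degree $D$, and a representation $\rho:\pi_1(M')\to\SL_2(\C)$ with
\[
\vol(\rho)\ \ge\ D\,(v_3\|M\|-\varepsilon).
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
We first claim that, for every $M$ and every $\rho:\pi_1(M)\to\SL_2(\C)$,
\begin{equation}\label{bound}
k\,|\vol(\rho)|\ \le\ v_3\,L_k^{\SL}(M).
\end{equation}
We may assume that $\vol(\rho)\neq0$ and, by (V3), that $\rho$ takes values in some $\SL_2(\OO)$. Put $\alpha=k\rho_*[M]$ and $n=L_k^{\SL}(M)$, which is finite by Lemma \ref{lem1}(a). Since norms are integers, we have $\|\alpha_v\|_\Z\le n$ for almost all $v$ of degree one. By Lemma \ref{lem2}, the key lemma applies with $\mu=1$ and $\ZZ=\ZZ_n$. It gives a class of norm at most $n$ whose volume is $\vol(\alpha)$. Now (V1) yields \eqref{bound}.

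If $M$ is hyperbolic, its holonomy lifts to $\SL_2(\C)$ and has volume $\vol(M)=v_3\|M\|$. Hence
\[
k\vol(M)\le v_3L_k^{\SL}(M)\le v_3\|k[M]\|_\Z ,
\]
and Theorem \ref{thmB} follows from Lemma \ref{lem1}(a).

For general $M$, take $M'$ and $\rho$ as in Proposition \ref{virtual}. By \eqref{bound} and Lemma \ref{lem1}(b),
\[
kD\,(v_3\|M\|-\varepsilon)\ \le\ v_3L_k(M')\ \le\ v_3D\,L_k(M).
\]
Divide by $v_3D$ and let $\varepsilon\to0$. Together with Lemma \ref{lem1}(a), this proves Theorem \ref{thmA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(i)]
Let $\mu\in\widehat D(N,M)$. By Proposition \ref{virtual} and (V3), there are a $D$-fold cover $M'$ and a representation $\rho:\pi_1(M')\to\SL_2(\OO)$ with $\vol(\rho)\ne0$. Put $\alpha=\rho_*[M']$.

To a $D$-fold cover $N'$ of $N$ we attach a marked group: the free product of the fundamental groups of its components, marked by the sum of their fundamental classes. There are finitely many such covers. Let $\ZZ$ be the resulting finite set.

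For a prime $v$, apply Lemma \ref{lem1}(b) to $\varphi'=\rho\bmod v$. By the definition of $\widehat D(N,M)$, there is $\psi:\pi_1(N)\to G$ with $\psi_*[N]=\mu\,\varphi_*[M]$. Applying $\tau$, we obtain
\[
\mu\,\alpha_v=\tau(\psi_*[N]),
\]
and the right side is the image of a member of $\ZZ$. Thus $\mu$ is an integer by the key lemma.

If $\mu\ne0$, the definition of $\widehat D(N,M)$ gives $L_{k|\mu|}(M)\le L_k(N)$ for all $k$. Theorem \ref{thmA} then gives $|\mu|\cdot\|M\|\le\|N\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
(a) Let $M$ be hyperbolic and $0\ne d\in\widehat D(N,M)$. In the preceding proof we can take $M'=M$ and the holonomy. The key lemma shows that $d\cdot\vol(M)$ is one of the finitely many volumes of representations of $\pi_1(N)$. By the J\o rgensen-Thurston theorem \cite[Chapter 6]{Thu}, the volumes of hyperbolic 3-manifolds have a positive lower bound, and each is attained finitely many times. So there are finitely many possibilities for $d$, for $\vol(M)$, and for $M$.

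(b) A non-zero degree is $\pm1$ by Theorem \ref{thmC}(i). A non-surjective endomorphism factors through an open subgroup of some index $D>1$. This subgroup is the completed fundamental group of a $D$-fold cover, so the degree lies in $D\Zh$ and cannot be $\pm1$. Finally, a surjective continuous endomorphism of a finitely generated profinite group is an automorphism.
\end{proof}

\subsection{Proof of the key lemma}\label{S33}

We first review the \'etale Chern class. Write $\Z/m(2)$ for the tensor square of the sheaf of $m$-th roots of unity. Let $A$ be a commutative ring in which $m$ is invertible. The equivariant second Chern class defines a homomorphism
\[
c_m:H_3(\SL(A))\longrightarrow H^1_{\text{\'et}}(\Spec A,\Z/m(2));
\]
see \cite[II]{Sou}. It is natural in $A$ and compatible with passing from $m$ to a divisor of $m$. We also denote its composite with $H_3(\SL_2(A))\to H_3(\SL(A))$ by $c_m$.

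We need one deep fact.

\begin{enumerate}
\item[(K)] For a number field $E$, the group $H_3(\SL(E))$ is finitely generated. For every prime $\ell$, the map
\[
\varprojlim_a c_{\ell^a}:\ H_3(\SL(E))\otimes\Z_\ell\longrightarrow H^1(E,\Z_\ell(2))
\]
has finite kernel.
\end{enumerate}

Indeed, $K_3(E)$ is finitely generated (Quillen, and \cite{Sou}), and its decomposable part is finite. The Hurewicz map $K_3(E)\to H_3(\SL(E))$ is onto with kernel killed by $2$ \cite[\S5]{Sus}. The Chern class is injective on $K_3^{\rm ind}(E)\otimes\Z_\ell$ by the theorem of Levine \cite{Lev} and Merkurjev-Suslin \cite{MS}.

We write $\Lambda_E$ for the lattice $H_3(\SL(E))/\text{torsion}$.

The first lemma is a form of the rigidity of secondary classes which is uniform in the prime.

\begin{lem}\label{rigid}
Let $(\Gamma,z)$ be a marked group. Choose one point $\rho_i$ in each connected component of the variety $\Hom(\Gamma,\SL_2(\Qb))$, and let $\OO$ be a ring of $S$-integers over which all $\rho_i$ are defined. Fix $m\geq 1$. Then, for almost all primes $v$ of $\OO$ and for every $\sigma:\Gamma\to\SL_2(\OO/v)$, there is an $i$ with
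\[
c_m(\sigma_*z)=c_m\bigl((\rho_{i*}z)_v\bigr).
\]
\end{lem}

\begin{proof}
Let $E$ be the fraction field of $\OO$. The functor $\Hom(\Gamma,\SL_2(-))$ is represented by a finitely generated ring $A$. Let $z_A\in H_3(\SL_2(A))$ be the image of $z$ under the universal representation. Every geometric component contains an $E$-point, and is therefore defined over $E$. Thus
\[
\Spec(A\otimes E)=\coprod_iR_i ,
\]
where $R_i$ is geometrically connected and $\rho_i\in R_i(E)$.

We claim that $c_m(z_A)$ vanishes on $R:=R_i\otimes_E\Qb$. It suffices to treat $m=\ell^a$. As $a$ varies, these classes form a Galois-invariant element of $H^1(R,\Z_\ell(2))$. This group is torsion-free, so it suffices to show that $H^1(R,\Q_\ell(2))$ has no non-zero invariant vector.

This follows from weights. Take a proper surjection $\widetilde R\to R$ with $\widetilde R$ smooth and quasi-projective. By cohomological descent, the kernel of $H^1(R,\Q_\ell)\to H^1(\widetilde R,\Q_\ell)$ is a subquotient of $H^0(\widetilde R\times_R\widetilde R,\Q_\ell)$. By the Gysin sequence of a smooth compactification, $H^1(\widetilde R,\Q_\ell)$ is an extension of a subspace of some $\Q_\ell(-1)^b$ by the first cohomology of an abelian variety. Pass to a number field over which all these data and their components are defined, and take a good prime of norm $q$. The eigenvalues of the geometric Frobenius on $H^1(R,\Q_\ell)$ then have absolute value $1$, $q^{1/2}$ or $q$. An invariant vector in $H^1(R,\Q_\ell(2))$ would require the eigenvalue $q^2$. This proves the claim.

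The Hochschild-Serre sequence
\[
0\to H^1(E,\Z/m(2))\to H^1(R_i,\Z/m(2))\to H^1(R,\Z/m(2))
\]
now shows that $c_m(z_A)|_{R_i}$ is pulled back from $\Spec E$. Evaluating at $\rho_i$, we see that it is the pull-back of $c_m(\rho_{i*}z)$.

\'Etale cohomology commutes with filtered colimits of rings. Hence the decomposition into the $R_i$, and these finitely many equalities, already hold over $A\otimes\OO[1/s]$ for some integer $s$ divisible by $m$. If $v\nmid s$, then $\sigma$ defines an $\OO$-algebra homomorphism $A\otimes\OO[1/s]\to\OO/v$. It factors through one member of the decomposition, and the naturality of $c_m$ gives the assertion.
\end{proof}

The second lemma detects finitely many classes at the same prime (cf.\ \cite{AB,CGZ}). Since $H_3(\SL_2(\OO/v))$ is finite, the reduction $x\mapsto x_v$ extends $\Zh$-linearly to $H_3(\SL_2(\OO))\otimes\Zh$.

\begin{lem}\label{cheb}
Let $E$ be the fraction field of $\OO$. Suppose that $x_1,\dots,x_r\in H_3(\SL_2(\OO))\otimes\Zh$ all have non-zero image in $\Lambda_E\otimes\Zh$. Then there are an integer $m$ and infinitely many primes $v$ of degree one such that $c_m((x_j)_v)\ne0$ for all $j$.
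\end{lem}

\begin{proof}
Choose a prime $\ell_j$ such that $x_j$ is non-zero in $\Lambda_E\otimes\Z_{\ell_j}$. We may assume that all $\ell_j$ are invertible in $\OO$. Let $\GG$ be the \'etale fundamental group of $\Spec\OO$. The $\ell_j$-adic Chern class of $x_j$ is represented by a continuous cocycle
\[
f_j:\GG\longrightarrow\Z_{\ell_j}(2),
\]
and by (K) its cohomology class is not torsion. Let $\chi_j$ be the $\ell_j$-adic cyclotomic character, and put $U=\bigcap_j\Ker\chi_j$.

The restriction $f_j|_U$ is a homomorphism, and we claim that it is non-zero. Otherwise $f_j$ would factor through the abelian group $\GG/U$. The identity $f_j(gh)=f_j(hg)$ would give
\[
(\chi_j(g)^2-1)f_j(h)=(\chi_j(h)^2-1)f_j(g).
\]
Fixing $g$ with $\chi_j(g)^2\ne1$, we would find that a non-zero multiple of $f_j$ is a coboundary. This is a contradiction.

Thus each $\Ker(f_j|_U)$ is a closed subgroup of infinite index in $U$, and has Haar measure zero in $U$. Choose $u\in U$ with $f_j(u)\ne0$ for all $j$. Choose a product $m$ of powers of the $\ell_j$ such that $f_j(u)\notin m\Z_{\ell_j}(2)$ for all $j$.

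Modulo $m$, the pairs $(\chi_j^2,f_j)$ define a continuous homomorphism from $\GG$ to a finite product of affine groups. By Chebotarev's theorem, infinitely many primes $v$ of degree one have a Frobenius element with the same image as $u$. For such a $v$, the Galois group of $\OO/v$ acts trivially on $\Z/m(2)$. The $\ell_j$-primary part of $c_m((x_j)_v)$ is then the homomorphism which sends Frobenius to $f_j(u)\bmod m$. It is non-zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
For each $(\Gamma,z)\in\ZZ$, choose representations $\rho_i$ as in Lemma \ref{rigid}. Enlarge $\OO$ and its fraction field $E$ so that all of them are defined over $\OO$. The hypothesis is preserved, because a prime of degree one of the larger ring lies over a prime of degree one with the same residue field. Let $B\subset H_3(\SL_2(\OO))$ be the finite set of all the classes $\rho_{i*}z$.

Suppose that $\beta-\mu\alpha$ is non-zero in $\Lambda_E\otimes\Zh$ for every $\beta\in B$. Lemma \ref{cheb} gives an integer $m$ and infinitely many $v$ of degree one with
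\[
c_m(\beta_v)\ne c_m(\mu\alpha_v)\qquad\text{for all }\beta\in B .
\]
On the other hand, for almost all of these $v$ we have $\mu\alpha_v=\sigma_*z$ by hypothesis. Lemma \ref{rigid}, applied with this $m$, then gives $c_m(\mu\alpha_v)=c_m(\beta_v)$ for some $\beta\in B$, again for almost all $v$. This is a contradiction.

Therefore $\beta=\mu\alpha$ in $\Lambda_E\otimes\Zh$ for some $\beta\in B$. By (V2), the volume factors through $\Lambda_E$, so $\alpha$ is non-zero in $\Lambda_E$. Take $\lambda:\Lambda_E\to\Z$ with $a:=\lambda(\alpha)\ne0$. Then
\[
\mu a=\lambda(\beta)\in\Z\cap a\Zh=a\Z .
\]
Since $\Zh$ is torsion-free, $\mu$ is an integer. Hence $\beta=\mu\alpha$ already in $\Lambda_E$, and $\vol(\beta)=\mu\vol(\alpha)$.
\end{proof}

\section{Proof of Proposition \ref{virtual}}\label{S4}

We deform the hyperbolic pieces slightly, so that their boundary holonomies agree up to roots of unity. They then agree exactly in a finite cover.

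\subsection{Reductions, and review of deformations of cusps}

Both $\vol(\rho)$ and $\|M\|$ are multiplicative under finite covers, so we may replace $M$ by any finite cover.

It suffices to find a representation in $\PSL_2(\C)$. Indeed, the preimage in $\SL_2(\C)$ of its image is a finitely generated linear group, and so has a subgroup of finite index which does not contain $-1$. Hence the representation lifts on a further finite cover.

We may also assume that $M$ is prime. To see this, let $M=M_1\#\cdots\#M_s$. Choose regular covers $M_i'$ of $M_i$, with deck groups $G_i$, carrying representations with error $\varepsilon/s$. The cover of $M$ with deck group $G=\prod G_i$ is a connected sum of $|G|/|G_i|$ copies of each $M_i'$ and some copies of $S^1\times S^2$. The free product of the given representations has the required volume.

The assertion is clear if $\|M\|=0$ or if $M$ is hyperbolic. So let $M$ be irreducible, with a non-trivial JSJ decomposition containing a hyperbolic piece. By \cite[Theorem A]{WZ}, the profinite topology of $\pi_1(M)$ induces the full profinite topology on the groups of the pieces and of the tori. Each Seifert piece has a finite cover $\Sigma\times S^1$, where $\Sigma$ is an annulus or an orientable surface of positive genus, and all further finite covers have the same form. We pass to a finite cover of $M$ and absorb the pieces $T^2\times I$ into their neighbors. We can then assume the following.

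\begin{enumerate}
\item[(C1)] The manifold $M$ is cut by incompressible tori into hyperbolic pieces and products $\Sigma\times S^1$, with $\Sigma$ of positive genus.
\item[(C2)] For each $n$, there is a connected finite cover $M_n\to M$ such that $\pi_1(T')\subset n\,\pi_1(T)$ whenever a torus $T'$ lies over one of these tori $T$.
\end{enumerate}

By a {\it cusp} $c$ we mean a side of one of the tori $T$ which faces a hyperbolic piece $Y$. Give each such $Y$ the complete structure compatible with the orientation of $M$. We recall Thurston's deformation theorem (\cite[Chapter 5]{Thu}, \cite{NZ}, \cite[Appendix B]{BP}).

There is a holomorphic family of representations $\rho_{Y,u}:\pi_1(Y)\to\PSL_2(\C)$, with one small complex parameter $u_c$ for each cusp of $Y$, such that $\rho_{Y,0}$ is the complete holonomy. After a conjugation depending holomorphically on $u$, an element $\gamma\in\pi_1(T)$ at the cusp $c$ acts on $\C\cup\{\infty\}$ by
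\[
w\longmapsto e^{h_c(u)(\gamma)}\,w+b_c(u)(\gamma),
\]
where $h_c(u)\in H^1(T;\C)$ is holomorphic in $u$ and
\begin{equation}\label{linear}
h_c(u)=u_c\,\omega_c+O(|u|^2).
\end{equation}
Here $\omega_c=b_c(0)$ is the translation homomorphism of the complete cusp, suitably normalized. The real-linear map $\omega_c:H_1(T;\R)\to\C$ is an isomorphism. It preserves orientation when $T$ is oriented as the boundary of $Y$.

If $h_c(u)$ is small and non-zero, then $\pi_1(T)$ also fixes a point of $\C$. Its action is then conjugate to $w\mapsto e^{h_c(u)(\gamma)}w$. We call the geodesic joining the two fixed points the {\it axis}.

\subsection{Construction of the representation}

\begin{proof}[Proof of Proposition \ref{virtual}]
{\bf Step 1: matching up to roots of unity.}
Let $u=(u_c)$ denote the parameters of all the pieces together. For each torus $T$ between two cusps $c$ and $c'$, fix $0\ne\xi_T\in H^1(T;\Z)$. For each torus $T$ between a cusp $c$ and a product piece, let $f_T\in\pi_1(T)$ be the class of the fiber. In these two cases, respectively, consider the equations
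\begin{equation}\label{match}
h_c(u)-h_{c'}(u)=\frac{2\pi i}{n}\,\xi_T,\qquad\qquad h_c(u)(f_T)=\frac{2\pi i}{n}.
\end{equation}

By \eqref{linear}, the linearized system splits according to the tori. The maps $\omega_c$ and $\omega_{c'}$ induce opposite orientations on $T$, so they form a $\C$-basis of $H^1(T;\C)$. Also $\omega_c(f_T)\ne0$. Hence the linearization is invertible. For large $n$, the inverse function theorem gives a solution of \eqref{match} with
\[
u_c=a_c/n+O(n^{-2}).
\]
Every constant $a_c$ is non-zero. In the first case this is because $\xi_T$ has real rank one, so it is not a complex multiple of $\omega_c$ or of $\omega_{c'}$. Thus $h_c(u)\ne0$, and every cusp has an axis.

\medskip
\noindent{\bf Step 2: the volume of a hyperbolic piece.}
Identify $Y$ with the complete manifold truncated along horospherical tori. Choose sections $s_u$ of the flat $\HH^3$-bundles over $Y$, depending smoothly on $u$, such that $s_0$ is the developing map.

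At a cusp, use the upper half-space coordinates $(x,y,r)$ given by the normalization above. The form
\[
\eta=-\frac{dx\wedge dy}{2r^2}
\]
is invariant under the stabilizer of $\infty$, and $d\eta$ is the volume form. For the solution $u$ of Step 1, extend $s_u$ over an outer collar of $T$ so that it takes values in the axis on the new boundary. The pull-back of $\eta$ vanishes there. By Stokes' theorem, the volume of the extended section is
\[
V_Y(u)=\int_Ys_u^*(d\vol)-\int_{\partial Y}s_u^*\eta .
\]
The right side is defined and continuous for all $u$ near $0$. At $u=0$, the first term is the volume of the truncated manifold, and the second term contributes the volume of the removed cusps. Hence $\sum_YV_Y(u)\to v_3\|M\|$ as $n\to\infty$. Fix $n$ so large that
\[
\sum_YV_Y(u)\ge v_3\|M\|-\varepsilon .
\]

\medskip
\noindent{\bf Step 3: gluing in a cover.}
Let $M'=M_n$ be as in (C2), and let $D$ be its degree. Over the hyperbolic pieces, pull back the flat bundles and the extended sections.

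To each torus $T'$ of $M'$ we attach a character $\chi_{T'}:\pi_1(T')\to\C^*$. It is the restriction of $e^{h_c(u)}$ if $T'$ lies over a torus with a cusp $c$, and it is trivial otherwise. By \eqref{match} and (C2), it does not depend on the choice of $c$. For the same reason, since $f_T$ is primitive, it kills the fiber of any adjacent product piece.

Let $\Sigma'\times S^1$ be a product piece of $M'$. The characters descend to the boundary circles of $\Sigma'$. Send each standard boundary generator of $\pi_1(\Sigma')$ to the corresponding diagonal map $w\mapsto\chi w$. Every diagonal map is a commutator: the map $w\mapsto a^2w$ is the commutator of $w\mapsto aw$ and $w\mapsto1/w$. Since $\Sigma'$ has positive genus, the assignment extends to a representation $\pi_1(\Sigma')\to\PSL_2(\C)$.

Choose a section of its flat $\HH^3$-bundle over $\Sigma'$, with boundary values in the axis from $0$ to $\infty$. Pull back the bundle and the section to $\Sigma'\times S^1$. This section has zero volume, because it factors through a surface.

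Along each torus $T'$, the flat bundles on the two sides have the same diagonal holonomy $\chi_{T'}$. Glue them by an isomorphism which matches the axes. In a collar of $T'$, interpolate between the two sections inside the bundle of axes. This is possible because an axis is contractible, and it contributes no volume. We obtain a flat $\PSL_2(\C)$-bundle over $M'$ with a section of total volume
\[
D\sum_YV_Y(u)\ \ge\ D\,(v_3\|M\|-\varepsilon).
\]
By (V3), its holonomy is the required representation.
\end{proof}

\section{Graph manifolds and cyclic branched covers}\label{S5}

\subsection{Proof of Theorem \ref{thmC}(ii)}

We use the following theorem of Nikolov and Segal \cite{NS}. There is a function $g(d)$ such that, in every finite group with $d$ generators, each element of the commutator subgroup is a product of $g(d)$ commutators.

\begin{lem}\label{genus}
Let $H$ be a finite group with $d$ generators. Let $S\to BH$ be a map from a compact connected oriented surface with one boundary circle. Then there is a map $S'\to BH$ from such a surface of genus $g(d)$, with the same boundary loop, for which $[S\cup-S']=0$ in $H_2(H)$.
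\end{lem}

\begin{proof}
Take a Schur cover $\widetilde H\to H$. It is finite, and its kernel $Z$ is central and lies in $[\widetilde H,\widetilde H]$. It follows that any lifts of generators of $H$ generate $\widetilde H$. There is an isomorphism $H_2(H)\to Z$ which sends the class of a closed surface to the product of the commutators of lifts of its standard generators.

Lift the images of the standard generators of $\pi_1(S)$ to elements $\tilde a_i,\tilde b_i\in\widetilde H$. Rewrite $\prod_i[\tilde a_i,\tilde b_i]$ as a product of $g(d)$ commutators in $\widetilde H$. The images of their entries in $H$ define $S'\to BH$. The class $[S\cup-S']$ maps to the identity of $Z$, so it is zero.
\end{proof}

\begin{rem}\label{surface}
Taking the boundary loop to be constant, we see that every class in $H_2(H)$ is represented by a closed surface of genus $g(d)$. Hence, for a closed surface, the analogue of $L_k$ is bounded in $k$. So the two-dimensional analogue of Theorem \ref{thmA} fails for every hyperbolic surface.
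\end{rem}

\begin{proof}[Proof of Theorem \ref{thmC}(ii)]
Since $\|M\|=0$, the manifold $M$ is a graph manifold in the sense of Waldhausen \cite{Wal} (see \cite{So1}). Thus it is a union of products $\Sigma_j\times S^1$, where each $\Sigma_j$ is a compact connected oriented surface with non-empty boundary. Here discs are allowed, and the tori need not be incompressible. We may assume that the gluing maps are linear. Let $d$ bound the ranks of the groups $\pi_1(\Sigma_j)$.

Let $N_0$ be obtained from $M$ by replacing each $\Sigma_j$ with the surface of genus $g(d)$ having the same boundary, and keeping the gluing matrices. We claim that
\begin{equation}\label{square}
\kappa^2\in\widehat D(N_0,M)\qquad\text{for every integer }\kappa\ge1.
\end{equation}

Let $c_1,\dots,c_b$ be the boundary loops of $\Sigma_j$. The element $c_1^\kappa\cdots c_b^\kappa$ lies in the commutator subgroup of $\pi_1(\Sigma_j)$. Hence there is a map $P_j\cup S_j\to\Sigma_j$ which is the standard $\kappa$-fold cover on each boundary circle. Here $P_j$ is a planar surface with $b+1$ boundary circles, and $S_j$ is a surface with one boundary circle, attached to the last of them. This map has degree $\kappa$.

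Multiply it by the $\kappa$-fold cover of $S^1$. On the boundary tori, the product map is multiplication by $\kappa$, which commutes with all gluing matrices. We thus obtain a closed manifold $N_\kappa$ and a map $N_\kappa\to M$ of degree $\kappa^2$.

Now let $\varphi:\pi_1(M)\to G$ be a homomorphism to a finite group. Let $H_j\subset G$ be the image of $\pi_1(\Sigma_j)$. The image of the fiber centralizes $H_j$. So, up to homotopy, the map $S_j\times S^1\to BG$ factors as
\[
S_j\times S^1\longrightarrow BH_j\times S^1\longrightarrow BG .
\]
Replace $S_j\to BH_j$ by the map $S_j'\to BH_j$ of Lemma \ref{genus}. This turns $N_\kappa$ into $N_0$. It changes the class in $H_3(G)$ by the images of the classes $[S_j\cup-S_j']\times[S^1]$, which are zero. Hence $N_0$ represents $\kappa^2\varphi_*[M]$, and \eqref{square} follows.

Let $N$ be the connected sum of four copies of $N_0$. By Lagrange's four-square theorem, $\widehat D(N,M)$ contains every non-negative integer. On each finite group $H_3(G)$, any $\mu\in\Zh$ acts as some non-negative integer. Therefore $\widehat D(N,M)=\Zh$. In particular, $L_k(M)\le L_1(N)$ for all $k$.
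\end{proof}

\subsection{Proof of Theorem \ref{thmD}}

\begin{proof}
We first show that
\begin{equation}\label{cofinal}
\sup_X\ \max_\CC\ \|k\cdot\Theta_{X,t}(\CC)\|_\Z=L_k(\widehat C^{\,t}_K).
\end{equation}
The left side is at most the right side, since $\Ker(\epsilon_X)$ is finite.

Conversely, let $\varphi$ be a homomorphism from $\pi_1(\widehat C^{\,t}_K)$ to a finite group. Let $\pi$ be the quotient of the knot group by the $t$-th power of a meridian. Then $\pi_1(\widehat C^{\,t}_K)$ has index $t$ in $\pi$. Choose a finite quotient $Q$ of $\pi$ whose kernel lies in $\Ker\varphi$.

The conjugacy class $X\subset Q$ of the meridian generates $Q$. So it is a finite connected quandle whose type divides $t$, and the Wirtinger generators define an $X$-coloring $\CC$. The composite of $\Gamma_\CC$ with the natural map $\As(X)\to Q$ is the restriction of $\pi\to Q$. The image of $\Ker(\epsilon_X)$ in $Q$ is $[Q,Q]$, which is also the image of $\pi_1(\widehat C^{\,t}_K)$. Hence $\varphi$ factors through $\Gamma_\CC$. Since homomorphisms do not increase norms, \eqref{cofinal} follows.

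By Theorem \ref{thmA}, it remains to check that
\[
\|\widehat C^{\,t}_K\|/t\longrightarrow\|S^3\setminus K\|\qquad(t\to\infty).
\]
Both sides are additive under connected sums of knots \cite{Gro,So1}, and both vanish for the unknot and for torus knots. So let $K$ be any other prime knot. The JSJ piece $Y$ of the exterior which is adjacent to $K$ is hyperbolic or a cable space. Let $Y(t)$ be its meridional orbifold filling of order $t$.

If $Y$ is hyperbolic, then $Y(t)$ is hyperbolic for large $t$, and $\vol Y(t)\to\vol Y$, by the hyperbolic Dehn filling theorem \cite{Thu,NZ}. If $Y$ is a cable space, then for $t\geq 2$ the orbifold $Y(t)$ is Seifert fibered over a disc with two cone points, and has incompressible boundary.

In both cases, for large $t$, the preimages of the JSJ tori are incompressible in $\widehat C^{\,t}_K$. They cut it into covers of $Y(t)$ and of the other pieces, of total degree $t$ over each. Adding the volumes of the hyperbolic pieces gives the required limit.
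\end{proof}

\end{document}
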